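# Multiprocessor Feasibility of Sporadic Tasks: Approximation Schemes via DP-Encoded Overload Certificates

Claude

*Autonomous unpublished manuscript*

## Abstract

We study a basic question of real-time scheduling: can a given system of sporadic tasks meet all its deadlines on $m$ processors, with preemption and migration, however its jobs arrive? The question is coNP-hard, so polynomial-time tests are measured by the extra processor speed they need. Speed $1+\epsilon$ has long been known to suffice on one processor. On $m$ identical processors, the best guarantee we know of has stood at $2-\frac1m+\epsilon$ since 2008. A central difficulty is that an overload may be visible only on a union of intervals, arranged on many time scales.

We give a $(1+\epsilon)$-speed test for every $\epsilon>0$, for any number of tasks and processors and for arbitrary deadlines. It is an efficient polynomial-time approximation scheme on identical processors, and a polynomial-time approximation scheme on processors of different speeds. When it rejects, it returns a polynomial-size encoding of an unschedulable job set, which may itself be exponentially large. The method adapts the frequency classes and DP-encoded policies that Segev (2026) introduced for warehouse lot scheduling, and uses them to construct near-worst-case arrival patterns.

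## 1 Introduction

The purpose of this paper is to show that the multiprocessor feasibility of sporadic tasks can be decided in polynomial time, up to an arbitrarily small increase in processor speed. The sporadic model goes back to Liu and Layland (1973) and Mok (1983), and is the standard description of recurring computations with hard deadlines. Its feasibility problem is well understood on one processor. On several processors, a constant gap has remained between the systems that efficient tests can reject and those they can accept.

The surrounding literature is too large to review here. We refer to the survey of Davis and Burns (2011), the book of Baruah, Bertogna and Buttazzo (2015), and the account of open problems by Baruah and Pruhs (2010). At a high level, the difficulty is that a job cannot use two processors at once. Short jobs may therefore fill the platform at scattered moments and starve a long job, while plenty of capacity goes unused in between. This effect can recur on every time scale in the input, and a test has to account for all possible arrival patterns.

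Section 1.1 defines the problem. Section 1.2 reviews what is known and states the questions we address. Section 1.3 presents our results and the origin of the ideas behind them.

### 1.1 Model formulation

**Sporadic tasks.** There are $n$ tasks. Task $i$ has an execution requirement $C_i$, a relative deadline $D_i$, and a minimum separation $P_i$, all arbitrary positive rationals. A job of task $i$ released at time $r\in\mathbb R$ must receive $C_i$ units of work within its *window* $(r,r+D_i)$. A finite job set is *legal* if any two releases of each task $i$ are at least $P_i$ apart.

**The platform.** There are $m$ processors with rational speeds $s_1\ge\dots\ge s_m>0$. They are *identical* if all speeds are equal, in which case $m$ may be given in binary. Preemption and migration are free. At any moment, a processor runs at most one job and a job runs on at most one processor.

When $D_i>P_i$, windows of the same task may overlap, and we treat both usual conventions for this case. Under the *sequential* convention, the jobs of a task run one at a time, in order of release, and we call each task a *thread*. Under the *concurrent* convention there is no such restriction, and each job is its own thread.

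**The feasibility problem.** The system is *feasible at speed $\sigma$* if every legal job set can be scheduled within its windows after all speeds are multiplied by $\sigma$. A *$\sigma$-speed test* must correctly report either that the system is infeasible at speed $1$, or that it is feasible at speed $\sigma$.

For a job set $J$, let $C(J)$ be its total requirement, and let $N_J(t)$ be the number of threads having a job in $J$ whose window contains $t$. Write $S(k)=s_1+\dots+s_{\min\{k,m\}}$. The next claim is a form of the classical flow criterion (Horn, 1974; Federgruen and Groenevelt, 1986), and is proved in Appendix A.1.

**Claim 1.1.** *The system is feasible at speed $\sigma$ if and only if every legal job set $J$ satisfies*
$$C(J)\le\sigma\int S(N_J(t))\,dt. \tag{1}$$

We call $J$ *overloaded* if it violates (1) with $\sigma=1$. Appendix A.2 explains why nothing changes if job sequences are infinite, or if parameters and release times are integers.

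### 1.2 Known results and open questions

**Hardness results.** Exact feasibility is coNP-hard already on one processor (Eisenbrand and Rothvoß, 2010), and strongly so (Ekberg and Yi, 2015). Some extra speed is therefore unavoidable for a polynomial-time test, unless $\mathrm P=\mathrm{NP}$. Bonifaci and Marchetti-Spaccamela (2012) gave an exact multiprocessor algorithm, which searches a state space of at least exponential size.

**Representation issues.** On one processor, infeasibility is always witnessed by a single interval (Baruah, Mok and Rosier, 1990), and this leads to a fully polynomial $(1+\epsilon)$-speed test (Albers and Slomka, 2004). On several processors, one needs unions of intervals (see Chen, Megow and Schewior, 2018).

For example, take two unit-speed processors and tasks with $(C,D,P)$ equal to $(2,3,4)$, $(1,1,2)$ and $(1,1,2)$. No legal job set forces more than $2|I|$ units of work into any one interval $I$. Yet if the first task is released at time $0$ and the other two at times $0$ and $2$, then (1) reads $6\le5\sigma$. Thus single intervals cannot give a $(1+\epsilon)$-speed test. Once unions are allowed, neither the intervals nor the release times have an evident short description.

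**Constant-factor tests via single intervals.** Baker and Cirinei (2006) studied the work that jobs are forced to perform inside one interval. Bonifaci, Marchetti-Spaccamela and Stiller (2012), in work first published in 2008, approximated its maximum density and obtained a polynomial-time $(2-\frac1m+\epsilon)$-speed test on identical processors. Their test also certifies that earliest-deadline-first scheduling succeeds at this speed. To our knowledge, theirs is the best polynomial-time guarantee to date.

Approximation schemes are known for *partitioned* scheduling, where migration is forbidden, under restrictions on the deadlines or with super-polynomial running time (Chen and Chakraborty, 2012; Bansal et al., 2014; see also Chen et al., 2018). They compare against the best partition, and so do not decide the problem studied here.

**Main open questions.** This leaves the following questions.

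- *Is there a polynomial-time $(1+\epsilon)$-speed test on multiprocessors?*
- *Does a system that is infeasible at speed $1+\epsilon$ always have a polynomial-size, efficiently checkable proof of infeasibility at speed $1$?*

### 1.3 Main contributions

We answer both questions affirmatively. Let $|\mathcal I|$ denote the binary input length.

**Theorem 1.2.** *For every $\epsilon\in(0,\frac12)$, and under either convention, there is a deterministic algorithm that either correctly reports that the system is feasible at speed $1+\epsilon$, or returns an encoding of a legal job set that cannot be scheduled at speed $1$. For some $g(\epsilon)=2^{O(\epsilon^{-1}\log\epsilon^{-1})}$, its running time is*

1. *$2^{g(\epsilon)}\cdot|\mathcal I|^{O(1)}$ on identical processors;*
2. *$|\mathcal I|^{g(\epsilon)}$ on processors of arbitrary speeds.*

Consequently, the minimum feasible speed can be approximated within factor $1+\epsilon$ in time of the same form.

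Our starting point is Segev's (2026) approximation scheme for economic warehouse lot scheduling with constantly many commodities. He groups commodities into frequency classes, aligns each class with a nested system of breakpoints, and lets distant classes interact only through a condensed statistic. One entry of his dynamic program then serves all intervals with the same statistics, so that a small table encodes an exponentially long policy. We apply this plan to the adversary who chooses the release times.

Two additions are needed. First, we place a price on time, which makes the tasks independent of one another and allows their number to be arbitrary. Second, a task with $D_i\ll P_i$ acts on two distant scales. To serve such tasks, each interval must report its cheapest windows on many scales, and we show that these reports take few values.

We also use the shifting technique of Hochbaum and Maass (1985), randomly translated grids as in Arora (1998), and the covering argument from the Hardy–Littlewood maximal inequality. Grouping tasks by deadline scale appears in the work on partitioned scheduling cited above.

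## 2 Toward a Dynamic Programming Approach

This section shows that a system which is infeasible at a slightly higher speed has a well-structured overload. We scale the input so that $s_1=1$. We may assume that $C_i\le D_i$ for all $i$, since otherwise a single job is overloaded. Throughout, $\epsilon\le\frac1{100}$ and $1/\epsilon$ is an integer. We prove Theorem 1.2 with $1+30\epsilon$ in place of $1+\epsilon$, which suffices after rescaling. The two kinds of platform are distinguished by one parameter,
$$\theta=\begin{cases}\epsilon&\text{if the processors are identical,}\\ \epsilon/m&\text{otherwise.}\end{cases}$$

**Outline.** Sections 2.1 and 2.2 produce a short overload together with prices that tolerate rounding. Sections 2.3 and 2.4 define frequency classes and align this overload with a nested grid.

### 2.1 Milestone I: Existence of short priced overloads

**Prices.** A *price function* is a step function $\lambda:\mathbb R\to[0,1]$ that equals $1$ outside a bounded interval. Let
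$$\psi(x)=\sum_{j=1}^m\max\{s_j-x,0\}.$$
This function is convex and nonincreasing, with $\psi(1)=0$ and $\psi(0)-\psi(x)\le mx$.

Given a job set $J$, a *piece* is a connected component of the union of the windows of one thread. Pieces of different threads are regarded as distinct. Every job belongs to one piece, and $C(X)$ denotes the total requirement of the jobs in piece $X$. The *surplus* of $J$ at prices $\lambda$ is
$$\Phi(J,\lambda)=C(J)-\sum_{X}\int_X\lambda-\int\psi(\lambda),$$
where $X$ ranges over the pieces of $J$.

**Claim 2.1.** *We have $\Phi(J,\lambda)\le C(J)-\int S(N_J)$, with equality for $\lambda(t)=s_{N_J(t)+1}$, where $s_j=0$ for $j>m$. In particular, a job set with positive surplus is overloaded.*

*Proof.* Since $s_j\le x+\max\{s_j-x,0\}$, we have $S(k)\le kx+\psi(x)$, and equality holds for $x=s_{k+1}$. Now integrate, using $\sum_X\int_X\lambda=\int N_J\lambda$. ∎

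**Padding.** A *padded* job set is a legal job set for the parameters $(C_i,(1+\epsilon)D_i,(1+\epsilon)P_i)$. Its windows, pieces and surplus refer to these parameters. The extra length will leave room for rounding.

**Theorem 2.2.** *Suppose the system is infeasible at speed $1+30\epsilon$. Then there are a padded job set $J$, a price function $\lambda$, and numbers $W$ and $\ell$ with the following properties.*

1. *Length: All windows lie in an interval of length $\ell$, where $D_{\min}\le\ell\le\min\{W,\,2D_{\max}/\epsilon\}$.*
2. *Surplus: $\Phi(J,\lambda)\ge17\epsilon W$, while $C(J)\le W$ and $\sum_X\int_X\lambda\le W$.*
3. *Dichotomy: For every piece $X$, either $\lambda$ vanishes on $X$ or $C(X)\ge\theta|X|$.*

Section 2.3 uses only the statement of this theorem.

### 2.2 Proof of Theorem 2.2

**Shortening and padding.** By Claim 1.1, some legal job set has a ratio $C(J)/\int S(N_J)$ greater than $1+30\epsilon$. Consider a uniformly translated set of equally spaced points, at distance $D_{\max}/\epsilon$. Each window contains one of these points with probability at most $\epsilon$. Hence, for some translation, deleting the jobs whose windows contain a point removes at most an $\epsilon$-fraction of the work.

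The union of the remaining windows has connected components of length at most $D_{\max}/\epsilon$. Both $C(J)$ and $\int S(N_J)$ are additive over these components, so one of them has ratio at least $(1-\epsilon)(1+30\epsilon)$. Keep its jobs only, and stretch the time axis by $1+\epsilon$.

This gives a padded set $J$ whose windows cover an interval $U$. Put $\ell=|U|$, $W=C(J)$ and $Z=\int S(N_J)$. Since $S(1)=1$ and $\epsilon\le\frac1{100}$,
$$\ell\le Z\le\frac{1+\epsilon}{(1-\epsilon)(1+30\epsilon)}\,W\le(1-20\epsilon)W.$$
This proves item 1. For $\lambda(t)=s_{N_J(t)+1}$, Claim 2.1 gives
$$\sum_X\int_X\lambda+\int\psi(\lambda)=Z,\qquad \Phi(J,\lambda)\ge20\epsilon W. \tag{2}$$
From now on, $W$, $\ell$ and $Z$ stay fixed.

**Ensuring the dichotomy.** First delete the jobs of every piece with $C(X)<\int_X\lambda$. This leaves the other pieces unchanged and does not decrease the surplus. Call a remaining piece *light* if $C(X)<\theta|X|$, and let $\Omega\subseteq U$ be the union of the light pieces.

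A minimal family of light pieces with union $\Omega$ covers each point at most twice, and each of its members satisfies $\int_X\lambda<\theta|X|$. Therefore,
$$b:=\int_\Omega\lambda\le2\theta|\Omega|.$$
Now reset $\lambda$ to $0$ on $\Omega$. This establishes item 3, increases none of the terms $\int_X\lambda$, and increases $\int\psi(\lambda)$ by at most $mb$.

**The loss in surplus.** It remains to show that $mb\le3\epsilon W$. If $\theta=\epsilon/m$, then $mb\le2\epsilon\ell\le2\epsilon W$.

If the processors are identical, the prices before the reset take only the values $0$ and $1$. For these prices, $|\Omega|\le b+|\{\lambda=0\}|$, and $m\,|\{\lambda=0\}|=\int\psi(\lambda)\le W$ by (2). Hence $mb\le2\epsilon(mb+W)$, which gives $mb\le3\epsilon W$. Item 2 now follows from (2). ∎

### 2.3 Milestone II: Frequency classes and the Alignment Theorem

**Grids.** Set
$$G=3/\epsilon,\qquad H=G^{2/\epsilon},\qquad B=1+\lceil\log_H(n/\epsilon^2)\rceil.$$
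A *grid* is specified by a shift $z\in\{0,\dots,\frac1\epsilon-1\}$ and a height $Q\ge1$. For integers $q\ge0$, let
$$L_q=G^{2z}H^{q-1}D_{\min}.$$
For $0\le q\le Q$, divide the *top block* $[0,L_Q]$ into *level-$q$ blocks* of length $L_q$. For $q\ge1$, a level-$q$ block consists of $H$ blocks of level $q-1$, which we call its *cells*.

**Frequency classes.** A number $x\ge D_{\min}$ is *critical* if $L_q/G<x\le GL_q$ for some $q\ge0$. Otherwise, since $GL_0<D_{\min}$, it has a unique *level* $q\ge1$ with
$$GL_{q-1}<x\le L_q/G. \tag{3}$$

Let $T_i=\max\{D_i,P_i\}$. If neither $D_i$ nor $T_i$ is critical, let $d(i)$ be the level of $D_i$, and let $p(i)$ be the minimum of $Q$ and the level of $T_i$. Such a task is *retained* if
$$p(i)-B\le d(i)\le Q.$$
The *frequency class* $\mathcal F_q$ consists of the retained tasks with $p(i)=q$.

A retained task is *local* if $d(i)=p(i)$, and *sparse* if $d(i)<p(i)$. A sparse task satisfies $P_i=T_i>GL_{p(i)-1}$ and $P_i>D_i$. For every retained task, let
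$$k_i=\lceil D_i/L_{d(i)-1}\rceil.$$
By (3), $k_i\le H/G$.

**The Alignment Theorem.** A padded job set is *aligned* if each of its jobs belongs to a retained task $i$, and its release time $r$ satisfies two properties.

1. *Windows respect level $d(i)$:* The interval $(r,r+(1+\epsilon)D_i)$ lies in one level-$d(i)$ block.
2. *Separations respect level $p(i)$:* If $p(i)<Q$, the interval $(r,r+(1+\epsilon)T_i)$ lies in one level-$p(i)$ block.

The second property lets a task start afresh in each block of its class.

**Theorem 2.3 (Alignment).** *Let $J$, $\lambda$ and $W$ be as in Theorem 2.2. There is a grid with $Q\le3+\log_H(2D_{\max}/D_{\min})$ such that, after a common translation of $J$ and $\lambda$, some aligned subset $J'\subseteq J$ has $C(J')\ge C(J)-5\epsilon W$.*

### 2.4 Proof of Theorem 2.3

**Choosing the shift.** The ranges $(L_q/G,GL_q]$ belonging to different shifts are disjoint. Each task therefore has a critical $D_i$ or $T_i$ for at most two of the $1/\epsilon$ shifts. Choose $z$ so that such tasks contribute at most $2\epsilon W$ work to $J$, and delete their jobs.

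**Choosing the height.** Let $Q$ be the least integer with $L_Q\ge\ell/\epsilon$. Then $Q\ge1$ and $L_Q<H\ell/\epsilon$. The stated bound on $Q$ follows from $H^{Q-2}D_{\min}\le L_{Q-1}<2D_{\max}/\epsilon^2$ and $H\ge\epsilon^{-2}$.

A task that still has jobs satisfies $D_i\le\ell\le L_Q$, so $d(i)\le Q$. If it is not retained, then $d(i)\le p(i)-1-B$. In this case $P_i>GL_{p(i)-1}$, so the task has at most $1+\ell/P_i\le L_Q/L_{p(i)-1}$ jobs. Each of them requires
$$C_i\le D_i\le L_{d(i)}\le L_{p(i)-1}H^{-B}.$$
The total work of all such tasks is thus at most
$$nL_QH^{-B}\le nH^{1-B}\ell/\epsilon\le\epsilon\ell\le\epsilon W.$$
We delete these jobs as well.

**Choosing the translation.** Extend the blocks periodically to the whole line, and translate $J$ by a uniform amount in $[0,L_Q)$. The interval from Theorem 2.2(1) crosses a level-$Q$ boundary with probability at most $\ell/L_Q\le\epsilon$. In that event, delete all jobs.

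Also delete each job that violates property 1 or property 2. By (3), each violation has probability at most $(1+\epsilon)/G\le\epsilon/2$. The expected work deleted in this step is at most $2\epsilon W$, so some translation attains this bound. The surviving jobs lie in one level-$Q$ block, which we move to $[0,L_Q]$. In total, we have deleted at most $5\epsilon W$ work. ∎

## 3 The Approximation Scheme

We now search for prices and jobs of positive surplus by dynamic programming over the levels of a grid.

**Outline.** Section 3.1 identifies the information that a block must pass to higher levels, and Section 3.2 condenses it. Sections 3.3 and 3.4 describe the dynamic program. Section 3.5 proves its correctness and bounds its running time.

### 3.1 Main result and optimal substructure

**Intent.** We will assign a value to each way of pricing the top block, and maximize this value exactly. A positive value will imply that an overloaded legal set exists. Conversely, infeasibility at speed $1+30\epsilon$ will imply that the maximum is positive for some grid. Together, these facts give Theorem 1.2.

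**Optimal substructure.** Once prices are fixed, the surplus is a sum over tasks, apart from the term $\int\psi(\lambda)$. Under alignment, a task in $\mathcal F_q$ also acts independently in different level-$q$ blocks. Within such a block, it needs little information about each cell.

- A local task has windows that span many cells, so it needs only their *average prices*.
- A sparse task places at most one job in a cell. It needs only the price of the *cheapest window* of its own length in that cell.

The position of a block plays no role. One solution can therefore be reused for all blocks that report the same statistics.

### 3.2 Approximate statistics

Let $\xi=\epsilon\theta$ and $\gamma=\xi/(Q+1)$. A *pricing* of a block assigns a constant price in $\{0,\gamma,2\gamma,\dots,1\}$ to each level-$0$ block within it.

**Fine and coarse averages.** For a level-$0$ block $A$, let $\mu(A)$ be its price. For a higher block with cells $A_1,\dots,A_H$, let $\mu(A)$ be the average of $\mu(A_1),\dots,\mu(A_H)$, rounded up to a multiple of $\gamma$. By induction, for a level-$q$ block, $\mu(A)$ is at least the true average price and exceeds it by at most $q\gamma$.

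Let $\Lambda$ consist of $0$ and the numbers $1,(1+\epsilon)^{-1},(1+\epsilon)^{-2},\dots$, up to and including the first one that is at most $\xi$. Its size is $R=O(\epsilon^{-1}\log\xi^{-1})$. Write $\lceil x\rceil_\Lambda$ for the least element of $\Lambda$ that is at least $x$, so that
$$\lceil0\rceil_\Lambda=0,\qquad x\le\lceil x\rceil_\Lambda\le(1+\epsilon)x+\xi. \tag{4}$$
The *coarse average* of $A$ is $\hat\mu(A)=\lceil\mu(A)\rceil_\Lambda$.

**Profiles of cheap windows.** For a block $A$ of level at least $1$ and an integer $1\le k\le H/G$, define
$$\rho_A(k)=\min\left\{\hat\mu(A),\ \min_{1\le h\le H-k+1}\Big\lceil\frac1k\sum_{j=h}^{h+k-1}\hat\mu(A_j)\Big\rceil_\Lambda\right\}. \tag{5}$$

**Claim 3.1.** *Some $k$ consecutive cells of $A$ have true average price at most $(1+\epsilon)\rho_A(k)$.*

*Proof.* This is immediate when the second term attains the minimum in (5). Otherwise, take $\lfloor H/k\rfloor$ disjoint runs of $k$ cells. They cover at least $H-k$ cells, so the cheapest has average price at most $\frac{H}{H-k}\hat\mu(A)\le(1+\epsilon)\hat\mu(A)$. ∎

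The *profile* of a level-$q$ block $A$ is the array
$$\pi_A(d,k)=\min\{\rho_{A'}(k):A'\subseteq A\text{ is a level-}d\text{ block}\},$$
indexed by $\max\{1,q-B+1\}\le d\le q$ and $1\le k\le H/G$. A level-$0$ block has the empty profile. Profiles combine without further rounding:
$$\pi_A(q,k)=\rho_A(k),\qquad \pi_A(d,k)=\min_h\pi_{A_h}(d,k)\quad(d<q). \tag{6}$$

A profile may have order $\log n$ entries. The first term in (5) is there to keep the number of profiles small nonetheless.

**Lemma 3.2.** *Over all pricings, a block of any given level has at most*
$$M=2^{HR}\cdot\min\{2^{B+R},\,(B+2)^R\}$$
*different profiles.*

*Proof.* Let $a(d)$ be the minimum of $\hat\mu(A')$ over the level-$d$ blocks $A'\subseteq A$. For any block, both terms in (5) are at least the smallest coarse average of its cells. The first term is the coarse average of the block itself. Consequently,
$$a(d-1)\le\pi_A(d,k)\le a(d). \tag{7}$$

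The relevant values $a(d)$ thus form a nondecreasing sequence of at most $B+1$ elements of $\Lambda$. There are at most $\binom{B+R}{R-1}\le\min\{2^{B+R},(B+2)^R\}$ such sequences.

Fix one of them, and suppose that $a(d)$ lies $u_d$ positions above $a(d-1)$ in $\Lambda$. Then $\sum_du_d<R$. By (7), the number of profiles consistent with this sequence is at most $\prod_d(u_d+1)^H\le2^{HR}$. ∎

### 3.3 The dynamic program: Guessing and state space

**Guessing.** We try every shift $z$ and every height $Q$ allowed by Theorem 2.3. This amounts to $O(|\mathcal I|/\epsilon)$ grids, each of which determines the frequency classes.

**State space.** The *signature* of a priced block $A$ is the pair $(\mu(A),\pi_A)$. A state $(q,\mu,\pi)$ consists of a level and a signature attained by some pricing of a level-$q$ block. By Lemma 3.2, there are at most $(1+1/\gamma)M$ states per level. By (5) and (6), the signature of a block is determined by the signatures of its cells.

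### 3.4 The dynamic program: Recursive equations

Fix a priced level-$q$ block $A$ with $q\ge1$. Write $L=L_{q-1}$, and measure time from the left end of $A$, so that cell $h$ is $[(h-1)L,hL]$. Call cell $h$ *safe* for task $i$ if $q=Q$ or $(H-h)L\ge P_i$. For each $i\in\mathcal F_q$, we define a set of plans, each with an amount of work and a charge. The *gain* $\Gamma_i(A)$ is the maximum of work minus charge over all plans, including the empty one.

**Step 1: Plans for a local task.** A plan is a vector $\nu\in\mathbb Z_{\ge0}^H$, where $\nu_h$ is the number of jobs released in cell $h$. We allow $\nu_h>0$ only if cell $h$ is safe and $h+k_i\le H$, and we require
$$\sum_{h=a}^{b}\nu_h\le\left\lfloor\frac{(b-a+1)L}{P_i}\right\rfloor+1\qquad\text{for all }1\le a\le b\le H. \tag{8}$$
Its work is $C_i\sum_h\nu_h$. A job released in cell $h$ *uses* cells $h,\dots,h+k_i$. Under the concurrent convention, the plan is charged $L\hat\mu(A_j)$ for every use of cell $j$. Under the sequential convention, it is charged this amount once for each cell $j$ that is used at all.

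The constraints (8) have consecutive ones in each row, so their matrix is totally unimodular. In the concurrent case, the gain is therefore the optimum of a linear program. In the sequential case, we enumerate the at most $2^H$ sets of cells allowed to contain releases, and solve one such program for each.

**Step 2: Plans for a sparse task.** A plan is a set $E$ of safe cells such that $(h'-h-1)L\ge P_i$ for all $h<h'$ in $E$. Its work is $C_i|E|$, and its charge is
$$(1+\epsilon)\,k_iL_{d(i)-1}\sum_{h\in E}\pi_{A_h}(d(i),k_i).$$
These profile entries exist because $q-B\le d(i)\le q-1$. The gain is found by enumeration.

**Step 3: Combining the cells.** Define the *value* of a priced block by $\mathrm{val}(A)=-L_0\psi(\mu(A))$ at level $0$, and by
$$\mathrm{val}(A)=\sum_{h=1}^H\mathrm{val}(A_h)+\sum_{i\in\mathcal F_q}\Gamma_i(A)$$
at level $q\ge1$. Let $F_q(\mu,\pi)$ be the maximum value of a level-$q$ pricing with signature $(\mu,\pi)$. The gains depend only on the signatures of the cells, and the cells can be priced independently. Hence
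$$F_q(\mu,\pi)=\max\left\{\sum_{h=1}^HF_{q-1}(\mu_h,\pi_h)+\sum_{i\in\mathcal F_q}\Gamma_i\right\}, \tag{9}$$
where the maximum is over all $H$-tuples of level-$(q-1)$ signatures that produce $(\mu,\pi)$, and $\Gamma_i$ is the gain for that tuple.

**Top level.** If some grid has an entry $F_Q(\mu,\pi)>0$, we report infeasibility and return its table, with a maximizing tuple and the corresponding plans stored at every state. Otherwise, we report feasibility at speed $1+30\epsilon$.

### 3.5 Analysis: Correctness and running time

**Soundness.** We first show that a positive entry encodes an actual overload.

**Lemma 3.3.** *If a pricing of the top block has positive value, then there is an overloaded legal job set.*

*Proof.* Let $\lambda$ equal this pricing on the top block and $1$ elsewhere. For each $i\in\mathcal F_q$ and each level-$q$ block, turn an optimal plan into jobs as follows.

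For a local task, scan the cells from left to right. Release each of the $\nu_h$ jobs of cell $h$ at the earliest time that is at least $(h-1)L$ and at least $P_i$ after the preceding release in this block. A job of cell $b$ is then released at time $(a-1)L+(j-1)P_i$, for some $a\le b$ and some $j\le\nu_a+\dots+\nu_b$. By (8), this time is at most $bL$. Every job is thus released in its designated cell, and its window lies in the cells that it uses.

For a sparse task and a cell $h\in E$, take a level-$d(i)$ block in that cell which attains $\pi_{A_h}(d(i),k_i)$. Release a job at the left end of the run of $k_i$ cells provided by Claim 3.1. Its window lies in this run. The condition on $E$ keeps the releases in the block at least $P_i$ apart.

Releases in different level-$q$ blocks are at least $P_i$ apart because only safe cells are used. The resulting set $J$ is therefore legal. Since $\hat\mu$ bounds the true average price from above, and by Claim 3.1, the total charge is at least $\sum_X\int_X\lambda$. The level-$0$ values sum to $-\int\psi(\lambda)$. It follows that $\Phi(J,\lambda)$ is at least the value of the pricing, so $J$ is overloaded by Claim 2.1. ∎

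The stored tuples and plans determine this job set. Its positive value can be checked directly on the table, without listing the jobs.

**Completeness.** We next show that the dynamic program finds an overload whenever it must.

**Lemma 3.4.** *If the system is infeasible at speed $1+30\epsilon$, then for one of the grids tried, some pricing of the top block has positive value.*

*Proof.* Take $J$, $J'$, $\lambda$, $W$ and the grid from Theorems 2.2 and 2.3. Price each level-$0$ block at the average of $\lambda$ over it, rounded up to a multiple of $\gamma$. Since $\psi$ is nonnegative, convex and nonincreasing, the level-$0$ values sum to at least $-\int\psi(\lambda)$.

If $\lambda$ has average $x$ over a block $A$, then $\mu(A)\le x+(Q+1)\gamma=x+\xi$. By (4),
$$\hat\mu(A)\le(1+\epsilon)x+(2+\epsilon)\xi,\qquad\text{and }\hat\mu(A)=0\text{ if }x=0. \tag{10}$$
We now construct plans whose total work is $C(J')$.

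*Local tasks.* Consider the jobs of $J'$ of a local task $i\in\mathcal F_q$ in one level-$q$ block. Assign a job released at time $r$ to cell $h=\lceil r/L\rceil+1$. By (3), $3L<\epsilon D_i$. The cells $h,\dots,h+k_i$ lie in $[r,r+D_i+3L]$, and hence in the job's padded window, up to endpoints. In particular, $h+k_i\le H$.

When $q<Q$, property 2 of alignment gives
$$hL+P_i\le r+2L+P_i\le r+(1+\epsilon)T_i\le HL,$$
so cell $h$ is safe. The jobs assigned to cells $a,\dots,b$ are released in $((a-2)L,(b-1)L]$ and are at least $P_i$ apart, so (8) holds. We have obtained a valid plan.

*Sparse tasks.* Consider a sparse task $i\in\mathcal F_q$. By property 1, each of its padded windows in $J'$ lies in a level-$d(i)$ block, and thus in one cell of a level-$q$ block. Let $E$ be the set of cells of a given level-$q$ block that contain such a window.

Distinct releases are at least $(1+\epsilon)P_i>P_i+3L$ apart. They therefore lie in distinct cells, and these cells satisfy the condition on $E$. Safety follows from property 2, as above.

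By the calculation for local tasks, applied at level $d(i)$, each padded window contains a run $Y$ of $k_i$ cells of its level-$d(i)$ block. By (5) and the definition of the profile, the charge for this job is at most $(1+\epsilon)|Y|$ times the rounded mean of $\hat\mu$ over the cells of $Y$.

*Bounding the charges.* We have attributed every charge to an interval $Y$, either one cell or one run, that lies in a piece of $J$. The intervals attributed to the same piece have disjoint interiors. Under the sequential convention, this is because a local task pays for each cell only once and the windows of a sparse task are disjoint. Under the concurrent convention, each piece is a single window.

If $\lambda$ has average $x$ over $Y$, then (4) and (10) bound the corresponding charge by
$$|Y|\,(1+\epsilon)\Big[(1+\epsilon)\big((1+\epsilon)x+(2+\epsilon)\xi\big)+\xi\Big]\le|Y|\big((1+4\epsilon)x+4\xi\big).$$
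The charge is zero when $x=0$.

Now apply the dichotomy of Theorem 2.2. A piece $X$ on which $\lambda$ vanishes is charged nothing. Any other piece satisfies $\xi|X|=\epsilon\theta|X|\le\epsilon C(X)$. In both cases, $X$ is charged at most $(1+4\epsilon)\int_X\lambda+4\epsilon C(X)$. The value of our pricing is therefore at least
$$\begin{aligned}
&C(J')-(1+4\epsilon)\sum_X\int_X\lambda-4\epsilon C(J)-\int\psi(\lambda)\\
&\qquad\ge\Phi(J,\lambda)-5\epsilon W-4\epsilon W-4\epsilon W\ \ge\ 4\epsilon W>0.\qquad∎
\end{aligned}$$

**Running time.** To evaluate (9) at one level, enumerate the tuples $(\hat\mu(A_h),\pi_{A_h})_{h\le H}$. There are at most $(RM)^H$ of them. A tuple determines all gains, which take $2^H\cdot\mathrm{poly}(H,|\mathcal I|)$ time to compute.

Given the tuple, the signature of the parent depends only on $\sum_h\mu_h$, which takes at most $1+H/\gamma$ values. A knapsack recursion over $h$ finds, for each value of this sum, the fine averages that are consistent with the tuple and maximize $\sum_hF_{q-1}(\mu_h,\pi_h)$. All table entries have a common denominator and numerators of bit length $\mathrm{poly}(H,|\mathcal I|)$. Since $Q=O(|\mathcal I|)$, the total time is
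$$(RM)^H\cdot2^H\cdot\mathrm{poly}(H,1/\xi,|\mathcal I|).$$
Note that $H=2^{O(\epsilon^{-1}\log\epsilon^{-1})}$ and $B\le3+\ln n$.

- *Identical processors.* Here $\xi=\epsilon^2$, so $R$ depends only on $\epsilon$. By Lemma 3.2, $M^H\le2^{H^2R}(B+2)^{HR}$. The inequality $x^t\le t!\,e^x$ gives $(B+2)^{HR}\le(HR)!\cdot O(n)$. The running time is thus $2^{H^{O(1)}}|\mathcal I|^{O(1)}$.
- *Arbitrary speeds.* Here $\xi=\epsilon^2/m$ with $m\le|\mathcal I|$, and $R=O(\epsilon^{-1}\log(m/\epsilon))$. By Lemma 3.2, $(RM)^H=2^{O(HB+H^2R)}=|\mathcal I|^{H^{O(1)}}$.

Together with Lemmas 3.3 and 3.4, this proves Theorem 1.2. ∎

**Approximating the minimum speed.** Let $\delta=\max_iC_i/\min\{D_i,P_i\}$. A single job, or a long periodic sequence of jobs of one task, shows that speed $\delta/m$ is necessary. Speed $n\delta$ is sufficient by (1), since the work of each task is at most $\delta$ times the measure of the union of its windows. Running the test at $O(\epsilon^{-1}\log(2nm))$ geometrically spaced speeds therefore determines the minimum feasible speed within factor $1+O(\epsilon)$.

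## 4 Concluding Remarks

Theorem 1.2 shows that any fixed amount of extra speed makes multiprocessor feasibility tractable, while with none it is coNP-hard. We close with three directions that our results leave open.

**The online version.** Feasibility allows the schedule to depend on future releases, and no online algorithm schedules every feasible sporadic system without extra speed (Fisher, Goossens and Baruah, 2010). Our test can be combined with any online algorithm that needs speed $\alpha$ on feasible job sets. Every accepted system then runs at speed $\alpha(1+\epsilon)$. It would be interesting to approximate the speed needed by the best online scheduler for a *given* system.

**The partitioned version.** Our alignment step discards a small fraction of the work. This is harmless when constructing an overload, but not when every task must be assigned to a processor. The method therefore does not directly give a polynomial-time scheme for partitioned scheduling.

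**A faster scheme?** The dependence on $1/\epsilon$ is doubly exponential, so the algorithm is of theoretical interest only. We do not know whether a fully polynomial scheme exists, as it does on one processor, or whether the exponent of $|\mathcal I|$ can be made independent of $\epsilon$ for arbitrary speeds.

## A Additional Proofs

### A.1 Proof of Claim 1.1

At time $t$, at most $N_J(t)$ jobs of $J$ can run, so they receive work at rate at most $\sigma S(N_J(t))$. This proves necessity. For sufficiency, we use two known facts.

1. Independent preemptable jobs can be completed in a common interval of length $\Delta$, on processors of speeds $\sigma s_1,\dots,\sigma s_m$, if and only if for every $k$, any $k$ of them require at most $\sigma\Delta S(k)$ work (Gonzalez and Sahni, 1978).
2. For a nondecreasing submodular function $f$ with $f(\emptyset)=0$, let $\mathcal P(f)=\{x\ge0:x(K)\le f(K)\text{ for all }K\}$. For any two such functions, $\mathcal P(f+f')=\mathcal P(f)+\mathcal P(f')$ (Schrijver, 2003, Chapter 44).

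Given a legal set $J$, cut time at all its releases and deadlines. For each resulting bounded interval $I$ and each $K\subseteq J$, let $f_I(K)=\sigma|I|\,S(N_K(t))$, where $t$ is any interior point of $I$. This is a nondecreasing concave function of a coverage function, and hence is nondecreasing and submodular.

Every subset of $J$ is legal. Thus (1) says that the vector of requirements lies in $\mathcal P(\sum_If_I)$. By fact 2, it is a sum of vectors $x^I\in\mathcal P(f_I)$. The vector $x^I$ assigns work only to jobs whose windows contain $I$. By fact 1, the total amounts that it assigns to the threads can be scheduled in $I$.

Finally, under the sequential convention, give each task's processing to its earliest released unfinished job. Within a task, earlier releases have earlier deadlines, so the usual exchange argument shows that all deadlines are still met. ∎

### A.2 Infinite sequences and integer release times

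An infinite legal sequence has finitely many releases in each bounded interval. The amounts $x^I$ from Appendix A.1 range over a product of compact intervals, and each constraint involves finitely many of them. If every finite subset of the jobs is schedulable, compactness therefore yields a schedule for the whole sequence.

Now suppose that all $D_i$ and $P_i$ are integers. Given a legal set $J$, draw $u$ uniformly from $[0,1)$ and replace each release time $r$ by $\lfloor r+u\rfloor$. The new set is legal. Almost surely, its number of active threads on $(k,k+1)$ equals $N_J(k+1-u)$ for every integer $k$. The expected value of $\int S(N_J)$ is thus unchanged. Hence, if some legal set violates (1), so does one with integer release times.
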